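# Boundary effects and quasi-periodic solutions of the Einstein equations near anti-de Sitter space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, asymptotically anti-de Sitter solutions of the Einstein–Klein–Gordon system which are quasi-periodic in time, with any prescribed number of frequencies. For the Dirichlet and Neumann conditions at infinity, the linear spectrum is completely resonant. A Robin condition breaks the dilation invariance at the conformal boundary and provides a parameter on which the frequencies depend non-degenerately. A Nash–Moser scheme in conformal coordinates then gives solutions whenever this parameter lies in a Cantor-like set of almost full Lebesgue measure.

## 1 Introduction

We study the four-dimensional Einstein–Klein–Gordon system with cosmological constant $-3$ and conformal mass,
$$\mathrm{Ric}(g)=2\,d\phi\otimes d\phi-(3+2\phi^2)g,\qquad \Box_g\phi+2\phi=0. \tag{1.1}$$
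Spherically symmetric solutions are written as
$$g=\frac{1}{\cos^2x}\Big(-B\,dt^2+\frac{dx^2}{A}+\sin^2x\;g_{S^2}\Big),\qquad 0\le x<\tfrac\pi2,\qquad A=B=1\ \text{ at }x=\tfrac\pi2. \tag{1.2}$$
Anti-de Sitter space (AdS) corresponds to $A=B=1$ and $\phi=0$. Infinity is timelike, so a boundary condition is needed there. In terms of the area radius $r=\tan x$, the reflecting Robin conditions are
$$\phi=\phi_1r^{-1}+\phi_2r^{-2}+O(r^{-3}),\qquad \phi_2=b\,\phi_1. \tag{1.3}$$
Local well-posedness for this problem is due to Holzegel and Warnick [15], and its static solutions were studied in [4].

On AdS, the function $\psi=r\phi$ solves $\psi_{tt}=\psi_{xx}$, with $\psi=0$ at $x=0$ and $\psi_x+b\psi=0$ at $x=\frac\pi2$. For $b>-\frac2\pi$ all modes oscillate. Their frequencies $\Omega_j(b)$ and $L^2$-normalized profiles $e_j$ are given by
$$\Omega_j\cot\big(\tfrac\pi2\Omega_j\big)=-b,\qquad \Omega_j\in(2j-2,2j),\qquad e_j(x)\propto\sin(\Omega_jx),\qquad j\ge1. \tag{1.4}$$
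In the Neumann case $b=0$ and the Dirichlet case $b=\infty$, all the frequencies are integers.

Dafermos and Holzegel conjectured that AdS is unstable under reflecting boundary conditions. Bizoń and Rostworowski [5] observed this numerically for a massless scalar field, and Moschidis [18] proved it for massless Vlasov matter. Some small solutions are nevertheless expected never to collapse [5, 10]. Maliborski and Rostworowski [16] computed time-periodic ones, formally and numerically. Solutions with several frequencies were then found for the resonant approximation [12], and numerically for the full equations by Choptuik, Santos and Way [9]. Robin conditions were explored numerically in [17].

Rigorous constructions of periodic waves are available for semilinear models on a fixed background [3, 6, 7], and the mode couplings of the Einstein–Klein–Gordon system are analysed in [8]. To our knowledge, the existence of a solution near AdS whose metric has two or more independent frequencies has remained open, for any reflecting boundary condition. Our aim is to construct such solutions.

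The starting point is an idea of Hassainia and Roulley [14]. The frequencies of a circular vortex patch in the plane are resonant. A boundary destroys the dilation invariance of the Euler equations, and the radius of the patch becomes a parameter to which degenerate KAM theory [2, 20] applies. Here the Dirichlet and Neumann conditions are the only members of the family (1.3) that are invariant under dilations of $r$. The length $b$ will play the role of the radius. Our main result is the following.

**Theorem 1.1.** *Let $-\frac2\pi<b_0<b_1$, let $\mathbb S\subset\mathbb N^*$ have $d\ge1$ elements, and fix $(\mathtt a_j)_{j\in\mathbb S}\in(0,\infty)^d$. There exist $\varepsilon_0,\delta,C>0$ such that, for each $\varepsilon\in(0,\varepsilon_0)$, there is a closed set $\mathcal C_\varepsilon\subset[b_0,b_1]$ with*
$$|\mathcal C_\varepsilon|\ge b_1-b_0-C\varepsilon^\delta$$
*and with the following property. For every $b\in\mathcal C_\varepsilon$, the problem (1.1)–(1.3) has a global solution, smooth across the centre, of the form*
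$$A=\mathbf A(\omega t,x),\qquad B=\mathbf B(\omega t,x),\qquad \phi=\sqrt\varepsilon\,\cot x\;\boldsymbol\psi(\omega t,x).$$
*The vector $\omega\in\mathbb R^d$ is Diophantine and $\mathbf A,\mathbf B,\boldsymbol\psi\in C^\infty(\mathbb T^d\times[0,\frac\pi2])$. As $\varepsilon\to0$, uniformly in $b\in\mathcal C_\varepsilon$ and in every $C^s$ norm,*
$$\omega_j-\Omega_j(b)\to0,\qquad \mathbf A,\mathbf B\to1,\qquad \boldsymbol\psi(\varphi,x)-\sum_{j\in\mathbb S}\mathtt a_j\cos\varphi_j\;e_j(x)\to0.$$
*All the frequencies $2\omega_j$, $j\in\mathbb S$, occur in the scalar curvature at the centre.*

Taking $\varepsilon=2^{-n}$ and using the Borel–Cantelli lemma gives a statement for a fixed boundary condition.

**Corollary 1.2.** *For almost every $b>-\frac2\pi$ and every finite non-empty $\mathbb S\subset\mathbb N^*$, AdS is a limit of smooth quasi-periodic solutions of (1.1)–(1.3) with $|\mathbb S|$ independent frequencies, bifurcating from the modes in $\mathbb S$.*

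The theorem does not cover the Dirichlet or Neumann condition, and it does not assert stability.

Let us outline the proof. The system is quasilinear and non-local, and its coefficients are singular at the centre. In [14] the transport part is straightened at each step of the iteration. We straighten the light cones once and for all by using conformal coordinates, in which the area radius becomes an unknown (Section 2).

Covariance then provides a good unknown in the sense of Alinhac [1]. It solves a flat wave equation with lower-order perturbations (Section 3). These perturbations belong to a class of matrices modelled on that of Grébert and Thomann [11] (Sections 4 and 5). As in Moser [19], the reducibility of the linearized equation is added to the system to be solved. We build an approximate right inverse in the sense of Zehnder [21] for the enlarged system (Section 6), and a single iteration concludes the proof (Section 7).

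**Notations.**

- We set $I=[0,\frac\pi2]$, $J=[b_0,b_1]$, $\langle l\rangle=\max(1,|l|)$ and $\omega_{\rm Eq}=(\Omega_j)_{j\in\mathbb S}$.
- We extend the frequencies by $\Omega_{-j}=-\Omega_j$ and write $\mathbb S^c=\{j\in\mathbb Z^*:|j|\notin\mathbb S\}$.
- The integer $q$ and the exponent $\tau$ are fixed in (3.5).
- For a function $u(b,\varphi,x)$, with $b$ in a relatively open set $O\subset J$, and for $s\in\mathbb N$, we put $\|u\|_s=\max_{k\le q}\sup_{b\in O}\|\partial_b^ku\|_{C^s(\mathbb T^d\times I)}$.
- $\Pi_N$ is the projector on the Fourier modes $|l|\le N$ in $\varphi$, and $\Pi_N^\perp=1-\Pi_N$.
- Constants may depend on $J$, $\mathbb S$ and $\mathtt a$. They never depend on $\varepsilon$, on $O$, or on the parameters $\gamma$ and $N$ introduced below.

## 2 Conformal reformulation

In this section we reduce (1.1) to two wave equations and a radial ordinary differential equation.

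### 2.1 Equations for the field, the radius and the mass

Let $\partial_\pm=\partial_x\pm\partial_t$. For the unknowns $\psi,\xi,M$, a subscript $\pm$ denotes these derivatives. We look for
$$g=\frac1{\cos^2\xi}\Big(\frac{\xi_+\xi_-}{A}(-dt^2+dx^2)+\sin^2\xi\;g_{S^2}\Big),\qquad \phi=\sqrt\varepsilon\,\psi\cot\xi. \tag{2.1}$$
We use the following functions of $(\xi,\psi,M)$ and of an extra variable $p$:
$$\begin{aligned}
A&=1+\varepsilon\cos^2\xi\,(\psi^2-M\cot\xi),\\
P&=A^{-1}\psi\,(\psi^2+M\cot\xi)/\sin^2\xi,\\
H&=A^{-1}\big[(\cot^2\xi+2\cos^2\xi)M+\psi^2\cot\xi\cos2\xi\big],\\
E&=(p-\psi\cot\xi)^2+\psi^2+\varepsilon(\psi^2-M\cot\xi)\big(p\cos\xi-\psi/\sin\xi\big)^2.
\end{aligned}$$
Note that $E$ is affine in $M$, and quadratic in $p$ with leading coefficient $A$. Set
$$p_\pm=\frac{\psi_\pm}{\xi_\pm},\qquad \bar p=\frac{p_++p_-}2,\qquad \tilde p=\frac{p_+-p_-}2,\qquad E^\pm=E|_{p=p_\pm},\qquad \kappa=\frac12\sum_\pm\xi_\pm E_M^\pm,$$
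and
$$F_1=\psi_{+-}-\varepsilon\xi_+\xi_-P,\qquad F_2=\xi_{+-}-\varepsilon\xi_+\xi_-H,\qquad \mathcal M^\pm=M_\pm-\xi_\pm E^\pm. \tag{2.2}$$

**Lemma 2.1.** *Suppose that $0<\xi<\frac\pi2$, $\xi_\pm>0$ and $A>0$. If $F_1=F_2=\mathcal M^\pm=0$, then (2.1) solves (1.1).*

*Proof.* By scaling we may take $\varepsilon=1$. Put
$$r=\tan\xi,\qquad m=M-r\psi^2,\qquad \nu=\frac{\cos^3\xi}{\sin\xi},\qquad k=\frac1{\sin\xi\cos\xi}.$$
Then
$$\begin{gathered}A=1-\nu m,\qquad AH=-\nu'm+2\psi^2\cot\xi,\qquad AP=\frac{\psi(m\cot\xi+2\psi^2)}{\sin^2\xi},\\
\mathcal M^\pm=\partial_\pm m-\xi_\pm\mathsf E(p_\pm),\qquad \mathsf E(p)=A(p-k\psi)^2-\frac{2\psi^2}{\cos^2\xi}.\end{gathered} \tag{2.3}$$
Write $g=\bar g+r^2g_{S^2}$. Let $\nabla$ and $\Box$ refer to $\bar g$, and let $^\circ$ denote the trace-free part. By (2.1), $|\nabla r|^2=1+r^2-m/r$. The equations $F_2=0$, $F_1=0$ and $\mathcal M^\pm=0$ become
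$$\Box r=2r+\frac m{r^2}+2r\phi^2,\qquad \Box\psi=\phi(\Box r-2r),\qquad \nabla m=2r^2(d\phi\otimes d\phi)^\circ\nabla r-2r^2\phi^2\nabla r.$$
If $K$ is the curvature of $\bar g$, then
$$\mathrm{Ric}(g)=K\bar g-\tfrac2r\nabla^2r+(1-r\Box r-|\nabla r|^2)g_{S^2}.$$
Hence the first equation is the spherical part of the Einstein equations. The second is the Klein–Gordon equation.

Differentiating the formula for $|\nabla r|^2$ and using the third equation gives $(\nabla^2r+r\,d\phi\otimes d\phi)^\circ\nabla r=0$. Since $\nabla r$ is not null, this trace-free tensor vanishes. The two sides of the Einstein equations therefore differ by $\lambda\bar g$ for some function $\lambda$. By the Bianchi identity and the Klein–Gordon equation, $\lambda r^2g_{S^2}$ is divergence free. This means that $\lambda\,dr=0$, so $\lambda=0$. ∎

We shall impose only the sum of the two mass equations. The next identity controls their difference.

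**Lemma 2.2.** *If $\mathcal M^++\mathcal M^-=0$, then $Q=\mathcal M^+$ satisfies*
$$Q_x-\kappa Q=2A\tilde p\,(\bar pF_2-F_1). \tag{2.4}$$

*Proof.* Take $\varepsilon=1$ and use (2.3). We have
$$2Q_x=\partial_-\mathcal M^+-\partial_+\mathcal M^-=\partial_+\big(\xi_-\mathsf E(p_-)\big)-\partial_-\big(\xi_+\mathsf E(p_+)\big).$$
The chain rule gives
$$\partial_\pm\big(\xi_\mp\mathsf E(p_\mp)\big)=\big[(\mathsf E-p\mathsf E_p)F_2+\mathsf E_pF_1\pm\xi_\mp\mathsf E_mQ\big]_{p=p_\mp}+\xi_+\xi_-\Gamma(p_\mp,p_\pm),$$
where
$$\Gamma(p,p')=H(\mathsf E-p\mathsf E_p)+P\mathsf E_p+\mathsf E_\xi+p'\mathsf E_\psi+\mathsf E_m\,\mathsf E(p').$$
Put $w=p-k\psi$ and $w'=p'-k\psi$. Using $\partial_\xi k+k^2=2/\cos^2\xi$ and $A(P-k\psi H)=-2m\psi\cot\xi$, we find
$$\Gamma=-\nu Aw^2w'^2-2kAww'-\frac{4\psi}{\cos^2\xi}(w+w')+\Gamma_0(\xi,\psi,m).$$
This expression is symmetric, so the terms in $\Gamma$ cancel. Finally, $\mathsf E-p\mathsf E_p+Ap^2$ and $\mathsf E_p-2Ap$ do not depend on $p$, and $\mathsf E_m=E_M$. This proves (2.4). ∎

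### 2.2 The quasi-periodic problem

From now on the unknowns are functions on $\mathbb T^d\times I$, and $\partial_t$ stands for $\omega\cdot\partial_\varphi$. Write $\xi=x+\zeta$ and $z=(\psi,\zeta,\omega)$. The functions $\psi$ and $\zeta$ are smooth, real and even in $\varphi$, and they satisfy
$$\psi|_{x=0}=0,\qquad \zeta|_{x=0}=\zeta|_{x=\pi/2}=0. \tag{2.5}$$
We take $\varepsilon$ small and $z$ close to
$$z_0=\Big(\sum_{j\in\mathbb S}\mathtt a_j\cos\varphi_j\,e_j(x),\;0,\;\omega_{\rm Eq}(b)\Big).$$

A *coefficient* is a smooth function obtained from $z,x,b,\varepsilon$ by finitely many of the following operations: differentiation, multiplication, composition with smooth functions, integration in $x$, and division by $x$ of a function vanishing at $x=0$. The symbol $\mathcal O(x^k)$ denotes $x^k$ times a coefficient.

At $x=0$, the functions $p_\pm$ and $\psi/\sin\xi$ all equal $\psi_x/\xi_x$. Hence
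$$\tilde p,\quad p_\pm-\psi\cot\xi,\quad p_\pm\cos\xi-\psi/\sin\xi\qquad\text{are }\mathcal O(x). \tag{2.6}$$
The equation $\mathcal M^++\mathcal M^-=0$ therefore reads $M_x-\kappa M=\mathcal O(x^2)$, where $\kappa=\mathcal O(x)$ and the right-hand side do not depend on $M$. We **define** $M$ to be its solution vanishing at $x=0$. Then
$$M=\mathcal O(x^3),\qquad A=1+\varepsilon\mathcal O(x^2),\qquad H,P=\mathcal O(x),\qquad Q|_{x=0}=0.$$
Our problem becomes
$$F(z):=(F_1,F_2,F_3)=0,\qquad F_3=(\psi_x+b\,\xi_x\psi)|_{x=\pi/2}. \tag{2.7}$$
By Lemma 2.2, a zero of $F$ satisfies $\mathcal M^\pm=0$. The function $F(z)$ is real and even in $\varphi$, because $\varphi\mapsto-\varphi$ exchanges $\partial_+$ and $\partial_-$.

## 3 Linearization and properties of the linear frequencies

We first separate the gauge part of the linearized equations. We then check the transversality of the frequencies (1.4).

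### 3.1 The linearized equations

Define $c_0,\dots,c_7$ by
$$\begin{gathered}c_0=\tfrac12\textstyle\sum_\pm\xi_\pm E^\pm_\psi,\quad xc_1=\tfrac12\sum_\pm E_p^\pm,\quad xc_2=2A\tilde p,\quad c_3=\xi_+\xi_-H_\psi,\quad c_4=x^2\xi_+\xi_-H_M,\\
c_5=\xi_+\xi_-(\bar pH_\psi-P_\psi),\qquad c_6=x\,\xi_+\xi_-(\bar pH_M-P_M),\qquad c_7=\bar p_x+\varepsilon\xi_x(\bar pH-P).\end{gathered}$$
By (2.6), all of them are coefficients. For $c_6$ this rests on the cancellation
$$A(\bar pH_M-P_M)=\frac{\cos\xi}{\sin^2\xi}\Big(\bar p\cos\xi-\frac\psi{\sin\xi}\Big)+\mathcal O(1)=\mathcal O(x^{-1}).$$

Given $f=(f_1,f_2,f_3)$ and a constant $\alpha_0$, consider the following system for $(h,v,\mathsf m,\alpha)$:
$$\mathsf m_x-\kappa\mathsf m=c_0h+x(c_1h_x+c_2v),\qquad \mathsf m|_{x=0}=0, \tag{3.1a}$$
$$\alpha_x-\varepsilon H\xi_x\alpha=\varepsilon(c_3h+c_4x^{-2}\mathsf m)+f_2,\qquad \alpha|_{x=\pi/2}=\alpha_0, \tag{3.1b}$$
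$$h_t=v+\tilde p\alpha+\rho_1, \tag{3.1c}$$
$$v_t=h_{xx}+\varepsilon(c_5h+c_6x^{-1}\mathsf m)+c_7\alpha+\bar pf_2-f_1+\rho_2, \tag{3.1d}$$
$$h|_{x=0}=0,\qquad (h_x+b\,\xi_xh)|_{x=\pi/2}=f_3. \tag{3.1e}$$
Consider also a vector field $Y=Y^+\partial_++Y^-\partial_-$ such that
$$\beta_\pm:=\partial_\pm Y^\mp=\frac\alpha{2\xi_\mp}+\rho_\pm,\qquad Y^++Y^-=0\quad\text{at }x=0\text{ and }x=\tfrac\pi2. \tag{3.2}$$
The functions $\rho=(\rho_1,\rho_2,\rho_\pm)$ are residuals. Here the unknowns may be complex, and no parity is required of them.

**Lemma 3.1.** *For smooth solutions of (3.1) and (3.2), the pair $(h+Y\psi,Y\xi)$ satisfies (2.5), and*
$$\big\|dF(z)[h+Y\psi,\,Y\xi,\,0]-f\big\|_0\le C\big(\|F(z)\|_1\|Y\|_1+\|\rho\|_1\big).$$

*Proof.* The first assertion holds because $Y$ is tangent to the boundary.

Regard $M$ for the moment as an independent unknown, and let $\delta_Y$ be the variation in the direction $(Y\psi,Y\xi,YM)$. From
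$$\partial_\pm(Yu)=Y\partial_\pm u+(\partial_\pm Y^\pm)\partial_\pm u+\beta_\pm\partial_\mp u$$
we obtain
$$\begin{aligned}
\delta_YF_1&=\textstyle\sum_\pm\big[\partial_\pm(F_1Y^\pm)+\partial_\pm(\beta_\mp\psi_\pm)-\varepsilon P\beta_\mp\xi_\pm^2\big],\\
\delta_YF_2&=\textstyle\sum_\pm\big[\partial_\pm(F_2Y^\pm)+\partial_\pm(\beta_\mp\xi_\pm)-\varepsilon H\beta_\mp\xi_\pm^2\big],\\
\delta_YF_3&=YF_3+\partial_x(Y^++Y^-)\,F_3+(\beta_--\beta_+)\psi_t,\\
\delta_Y\mathcal M^\pm&=Y\mathcal M^\pm+(\partial_\pm Y^\pm)\mathcal M^\pm+\beta_\pm\mathcal M^\mp+4A\tilde p^2\beta_\pm\xi_\mp.
\end{aligned}$$
The last line uses $E^\mp-E^\pm-E_p^\pm(p_\mp-p_\pm)=4A\tilde p^2$.

Now add the variation in the direction $(h,0,\mathsf m)$, and set aside the terms containing $F$, $Q$ or $\rho_\pm$. The variations of $F_1$, $F_2$ and $\frac12(\mathcal M^++\mathcal M^-)$ are then
$$\begin{gathered}
h_{xx}-\partial_t(h_t-\tilde p\alpha)+\partial_x(\bar p\alpha)-\varepsilon P\xi_x\alpha-\varepsilon\xi_+\xi_-(P_\psi h+P_M\mathsf m),\\
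\alpha_x-\varepsilon H\xi_x\alpha-\varepsilon\xi_+\xi_-(H_\psi h+H_M\mathsf m),\\
\mathsf m_x-\kappa\mathsf m-c_0h-xc_1h_x-2A\tilde p\,(h_t-\tilde p\alpha).
\end{gathered}$$
By (3.1) they equal $f_1-\partial_t\rho_1-\rho_2$, $f_2$ and $-2A\tilde p\rho_1$ respectively. In the same way the variation of $F_3$ is $f_3$, since $\xi_+=\xi_-$ at $x=\frac\pi2$.

It remains to compare $\mathsf m+YM$ with the true variation of $M$. Their difference $n$ vanishes at $x=0$. Moreover, $n_x-\kappa n$ is a sum of terms $\mathcal O(x)\rho$ and of first derivatives of $Y$ multiplied by $Q$. Lemma 2.2 gives $\|x^{-2}Q\|_0\le C\|F\|_0$, and so
$$\|x^{-2}n\|_0\le C(\|F\|_0\|Y\|_1+\|\rho\|_0).$$
Since $P_M$ and $H_M$ are $\mathcal O(x^{-2})$, the lemma follows. ∎

### 3.2 Transversality of the frequencies

The function $\Omega\mapsto-\Omega\cot(\frac\pi2\Omega)$ has positive derivative on each interval $(2j-2,2j)$. Hence $\Omega_j$ is analytic on $(-\frac2\pi,\infty)$. For $j\ge1$ write $\Omega_j=2j-1+\eta_j$, and set $\eta_{-j}=-\eta_j$ and $\eta_0=0$. Then $\eta_j$ solves
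$$\eta=\frac2\pi\arctan\frac{bu}{1+u\eta},\qquad u=\frac1{2j-1}. \tag{3.3}$$
The implicit function theorem at $u=0$ shows that
$$\sup_{j}\sup_J|\eta_j|<1,\qquad \sup_J|\partial_b^k\eta_j|\le C_k|j|^{-1}\quad(k\ge0,\ j\ne0). \tag{3.4}$$

**Lemma 3.2.** *The functions $1,\eta_1,\eta_2,\dots$ are linearly independent on $J$.*

*Proof.* By (3.3), the coefficient of $b^k$ in the Taylor series of $\eta$ at $b=0$ is an odd polynomial $T_k(u)$. With $\theta=u\eta$ and $b'=bu^2$, equation (3.3) becomes
$$\theta=\frac2\pi\,\frac{b'}{1+\theta}+\dots,$$
where the omitted terms contain only negative powers of $u$. The solution of $\theta(1+\theta)=2b'/\pi$ vanishing at $b'=0$ has non-zero Taylor coefficients of every order $k\ge1$. Therefore $T_k$ has degree exactly $2k-1$.

A finite relation $\sum_j\lambda_j\eta_j=\lambda_0$ on $J$ extends by analyticity to $b=0$. It gives $\lambda_0=0$ and, by induction on $k$,
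$$\sum_j\lambda_j(2j-1)^{1-2k}=0\qquad\text{for all }k\ge1.$$
This is a Vandermonde system, so all the $\lambda_j$ vanish. ∎

**Lemma 3.3.** *There exist $q_0\in\mathbb N^*$ and $\varrho>0$ such that*
$$\min_{b\in J}\ \max_{i\le q_0}\big|\partial_b^i(\omega_{\rm Eq}\cdot l+n+\eta_j-\eta_k)\big|\ge\varrho\,|l|$$
*for all $l\in\mathbb Z^d\setminus\{0\}$, $n\in\mathbb Z$ and $j,k\in\mathbb S^c\cup\{0\}$.*

*Proof.* Otherwise there is a sequence of such functions, divided by $|l|$, whose derivatives of every order tend to zero along a convergent sequence of points of $J$. The ratios $n/|l|$ are then bounded. After extraction, $l/|l|$, $n/|l|$ and $1/|l|$ converge, and each of $j,k$ is constant or tends to infinity in modulus.

By (3.4), the functions converge in $C^\infty(J)$. The limit is the sum of $\omega_{\rm Eq}\cdot\bar l$, with $|\bar l|=1$, of a constant, and of a combination of at most two functions $\eta_j$ with $j\in\mathbb S^c$. It is analytic and has a zero of infinite order, so it vanishes identically. This contradicts Lemma 3.2. ∎

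We now fix
$$q=4d^2q_0+1,\qquad \upsilon=\frac1{q-1},\qquad \tau=\frac{2(d+2)}{\upsilon^2}. \tag{3.5}$$

## 4 Functions and operators

This section collects the functional framework.

For $n=1,2$, let $\mathfrak s_n$ be the space of sequences $(y_j)_{j\in\mathbb Z^*}$ with norm $\sup_j|j|^n|y_j|$. Let $\mathfrak B$ and $\mathfrak B^+$ be the spaces of complex matrices indexed by $\mathbb Z^*$ with norms
$$|R|_{\mathfrak B}=\sup_{j,k}|j||R_{jk}|,\qquad |R|_{\mathfrak B^+}=\sup_{j,k}|j|\langle j-k\rangle|R_{jk}|.$$

**Lemma 4.1.** *The following products are bounded bilinear maps:*
$$\mathfrak B^+\times\mathfrak B^+\to\mathfrak B^+,\quad \mathfrak B^+\times\mathfrak B\to\mathfrak B,\quad \mathfrak B\times\mathfrak B^+\to\mathfrak B,\quad \mathfrak B\times\mathfrak s_2\to\mathfrak s_1,\quad \mathfrak B^+\times\mathfrak s_n\to\mathfrak s_n.$$

*Proof.* By the Cauchy–Schwarz inequality, $\sup_j\sum_k|k|^{-1}\langle j-k\rangle^{-1}<\infty$. Combine this with $\sum k^{-2}<\infty$, with $\langle j-j'\rangle\le\langle j-k\rangle+\langle k-j'\rangle$ and with $|j|\le\langle j-k\rangle+|k|$. ∎

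For a function of $(b,\varphi)$ with values in one of these spaces and with Fourier coefficients $u_l$, we set
$$\|u\|_s=\max_{k\le q}\sup_{b\in O}\sum_l\langle l\rangle^s|\partial_b^ku_l|.$$
These norms and the $C^s$ norms control each other with a loss of at most $d+1$ derivatives.

We use the standard tame calculus [13]. All our norms satisfy the interpolation inequalities and the product law $\|uw\|_s\le C_s(\|u\|_s\|w\|_0+\|u\|_0\|w\|_s)$. The operations defining coefficients are smooth tame maps, and so are their compositions. For division by $x$ this follows from the first of the identities
$$\frac{u(x)-u(0)}x=\int_0^1u_x(\theta x)\,d\theta,\qquad \frac1{x^2}\int_0^xx'u(x')\,dx'=\int_0^1\theta\,u(\theta x)\,d\theta. \tag{4.1}$$

We shall also use Neumann series. If $T$ is a Fourier multiplier in $\varphi$ which is bounded together with its $b$-derivatives, then for $n\ge1$
$$\|(RT)^nw\|_s\le(n+1)^{s+1}C^n\|R\|_0^{n-1}\big(\|R\|_0\|w\|_s+\|R\|_s\|w\|_0\big),$$
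with $C$ independent of $s$. Thus $(1-RT)^{-1}$ satisfies tame estimates for every $s$ as soon as $\|R\|_0$ is small.

Finally, there are smoothing operators $S_N$ such that
$$\|S_Nu\|_{s+s'}\le C_{s,s'}N^{s'}\|u\|_s,\qquad \|u-S_Nu\|_s\le C_{s,s'}N^{-s'}\|u\|_{s+s'}. \tag{4.2}$$
For matrices and constants we take $\Pi_N$. For $\psi$ and $\zeta$ we extend in $x$, convolve with an even kernel, and subtract a function affine in $x$ to restore (2.5).

## 5 The extended functional and regularity aspects

We now write (3.1) as an infinite system and add its reducibility to the equations.

### 5.1 Matrix form of the linearized equations

For $j\in\mathbb S$, put $\mathbf e_{\pm j}=e^{\pm i\varphi_j}e_j$ and $\omega_{-j}=-\omega_j$. For $j\in\mathbb S^c$, put $\mathbf e_j=e_{|j|}$ and $\omega_j=0$. We use the coordinates
$$h=\sum_{j\in\mathbb Z^*}y_j\mathbf e_j,\qquad v=\sum_{j\in\mathbb Z^*}i\Omega_jy_j\mathbf e_j,\qquad y_j=\frac12\int_I\Big(h+\frac v{i\Omega_j}\Big)\bar{\mathbf e}_j\,dx. \tag{5.1}$$
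Equations (3.1a) and (3.1b) determine $\mathsf m$ and then $\alpha$ by quadrature. Let
$$\Sigma=\varepsilon(c_5h+c_6x^{-1}\mathsf m)+c_7\alpha+\bar pf_2-f_1.$$
When $\rho_1=\rho_2=0$, the weak form of (3.1c)–(3.1e) is
$$\partial_ty_j=i(\Omega_j-\omega_j)y_j+\frac12\int_I\tilde p\,\alpha\,\bar{\mathbf e}_j+\frac1{2i\Omega_j}\Big[\int_I\Sigma\,\bar{\mathbf e}_j+\big((f_3-b\zeta_xh)\bar{\mathbf e}_j\big)\big|_{x=\pi/2}\Big]. \tag{5.2}$$
Let $\mathcal D$ be the diagonal matrix with entries $\Omega_j$ for $j\in\mathbb S^c$ and $0$ otherwise. We write (5.2) as
$$\mathcal Ly=\mathsf f,\qquad \mathcal L=\partial_t-i\mathcal D-\mathcal R(z),$$
where $\mathsf f$ collects the terms generated by $f$ and $\alpha_0$.

**Lemma 5.1.** *The map $z\mapsto\mathcal R(z)$ is a smooth tame map into $\mathfrak B$-valued functions, and $\|\mathcal R(z_0)\|_s\le C_s\varepsilon$. The source $\mathsf f$ takes values in $\mathfrak s_1$ and is a tame function of $(z,f,\alpha_0)$, linear in $(f,\alpha_0)$.*

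*Proof.* To compute the $k$-th column, take $f=0$, $\alpha_0=0$ and $(h,v)=(\mathbf e_k,i\Omega_k\mathbf e_k)$. Both $h_x$ and $v$ have primitives which are bounded uniformly in $k$. Integrating by parts in (3.1a) and then using (3.1b), we get, uniformly in $k$,
$$|\mathsf m|\le Cx,\qquad |\alpha_x|\le C\varepsilon/x,\qquad |\alpha|\le C\varepsilon(1+|\log x|). \tag{5.3}$$
Since $\tilde p=\mathcal O(x)$, both $\Sigma$ and $\partial_x(\tilde p\alpha)$ are $O(\varepsilon)$ in $L^1(I)$. An integration by parts in the first integral of (5.2) shows that both integrals contribute $O(\varepsilon/|j|)$. The boundary term contributes $O(|\zeta_x|/|j|)$. The remaining entries are $i(\Omega_j-\omega_j)$ for $|j|\in\mathbb S$. The last two contributions vanish at $z_0$.

These bounds involve only the $C^1(I)$ norms of finitely many coefficients, including the integrating factors. By (3.4) they persist when $e_j,e_k,\Omega_j,\Omega_k$ are differentiated in $b$. Hence $\mathcal R$ is a sum of bounded multilinear maps from $C^1(I)$ to $\mathfrak B$, smooth in $(b,\varphi)$, evaluated on coefficients. It is therefore smooth and tame.

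The part of $\alpha$ generated by $f_2$ and $\alpha_0$ is smooth, and the same argument applies to $\mathsf f$. ∎

### 5.2 The functional

A *normal form* is a matrix $\mathcal N\in\mathcal D+\mathfrak B$ which is independent of $\varphi$ and block diagonal. It has one block $\mathcal N_0$ of size $2d$, on the indices $|j|\in\mathbb S$, and scalar blocks $\mathcal N_j$ for $j\in\mathbb S^c$. Its entries may be complex.

For a function $U(\varphi)$ with values in $1+\mathfrak B^+$, set
$$G=\mathcal LU-U(\partial_t-i\mathcal N)=(\partial_tU)-i[\mathcal D,U]-\mathcal R(z)U+iU(\mathcal N-\mathcal D).$$
By Lemma 4.1, $G$ takes values in $\mathfrak B$. Our unknown and our functional are
$$Z=(z,\,U-1,\,\mathcal N-\mathcal D),\qquad \mathcal F(Z)=(F,G),\qquad Z_0=(z_0,0,0).$$

From now on $\sigma$ denotes an integer depending only on $d,q,\tau$. We shall increase it finitely many times. We always assume that
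$$\|Z-Z_0\|_\sigma\le\sqrt\varepsilon. \tag{5.4}$$
The preceding results give
$$\begin{gathered}\|\mathcal F(Z_0)\|_0\le C\varepsilon,\qquad \|\mathcal F(Z)\|_s\le C_s(1+\|Z\|_{s+\sigma}),\\ \|d\mathcal F(Z)\hat Z\|_0\le C\|\hat Z\|_\sigma,\qquad \|d^2\mathcal F(Z)[\hat Z,\hat Z]\|_0\le C\|\hat Z\|_\sigma^2.\end{gathered} \tag{5.5}$$
We write $u\prec w$ if, for all $s$,
$$\|u\|_s\le C_s\big(\|w\|_{s+\sigma}+\|Z\|_{s+\sigma}\|w\|_\sigma\big). \tag{5.6}$$
This relation is transitive, up to an increase of $\sigma$.

### 5.3 Spatial regularity

The space $\mathfrak s_2$ carries little regularity in $x$, so we recover regularity from the equations. Fix $C_0>\max\mathbb S$ so large that $|\omega\cdot l-\Omega_j|\ge|j|/2$ whenever $|j|>C_0\langle l\rangle$. Let $\Pi^{\rm c}$ be the projector on the cone $|j|\le C_0\langle l\rangle$.

**Lemma 5.2.** *Let $f$ be smooth, and let $y$ and $\mathsf r=\Pi^{\rm c}\mathsf r$ be smooth in $\varphi$ with values in $\mathfrak s_2$ and $\mathfrak s_1$ respectively. Suppose that $\mathcal Ly=\mathsf f+\mathsf r$. Then $(h,v,\mathsf m,\alpha)$ is a smooth solution of (3.1), with*
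$$(\rho_1,\rho_2)\prec\mathsf r,\qquad (h,\alpha)\prec(y,\mathsf r,f,\alpha_0).$$

*Proof.* Let $(\rho_1,\rho_2)$ be the pair associated with $\mathsf r$ by (5.1). On the cone an $x$-derivative costs at most $C\langle l\rangle$, which gives the first estimate. We have $h\in H^1(I)$ and $v\in L^2(I)$, and (3.1) holds weakly.

Let $\Theta_s$ be the right-hand side of (5.6) for $w=(y,\mathsf r,f,\alpha_0)$. By interpolation, $(1+\|Z\|_{k+\sigma})\Theta_{s-k}\le C_s\Theta_s$. Multiplication by coefficients therefore preserves the bounds below, all of which include $q$ derivatives in $b$.

Summing (5.3) against $y$ bounds the $\varphi$-derivatives of order $s$ of $h$, $x^{-1}\mathsf m$ and $\alpha/(1+|\log x|)$ by $C_s\Theta_s$. After increasing $\sigma$, we obtain the same bound successively:

- for $v$, by (3.1c);
- for $h_{xx}$ in $L^1(I)$, and hence for $h_x$, by (3.1d);
- for $x^{-2}\mathsf m$, by (3.1a) and (4.1);
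- for $\alpha$ and $\alpha_x$, by (3.1b).

This is the case $n=1$ of the following statement. The derivatives of $h$ and $\alpha$ of total order $s$, with at most $n$ derivatives in $x$, are bounded by $C_s\Theta_s$. So are the derivatives of $v$ and $x^{-2}\mathsf m$ of total order $s-1$, with at most $n-1$ derivatives in $x$.

To pass from $n$ to $n+1$, use in turn (3.1d) for $h$, (3.1c) for $v$, (3.1a) and (4.1) for $x^{-2}\mathsf m$, and (3.1b) for $\alpha$. None of these steps increases $s$. This proves the lemma. ∎

## 6 Construction of an approximate right inverse

For $j,k\in\mathbb S^c\cup\{0\}$, the *divisors of order $l$* are the following linear maps, which act on spaces of dimension at most $4d^2$:
$$\begin{aligned}
&\omega\cdot l+n,&&l\ne0,\ n\in\mathbb Z,\\
&\omega\cdot l-\mathcal N_j,&&(l,j)\ne(0,0),\\
&X\mapsto(\omega\cdot l)X-\mathcal N_jX+X\mathcal N_k,\qquad&&(l,j)\ne(0,k).
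\end{aligned} \tag{6.1}$$
We say that $Z$ is *$(\gamma,N)$-non-resonant* at $b$ if every divisor with $|l|\le N$ has smallest singular value at least $\gamma\langle l\rangle^{-\tau}$.

A divisor of the third kind is bounded below by $|j-k|/2$ when $|j-k|\ge C\langle l\rangle$. Its $b$-derivatives are always $O(\langle l\rangle)$. Under non-resonance, its inverse and the first $q$ derivatives in $b$ of this inverse are therefore bounded by
$$C\big(\gamma^{-1}\langle l\rangle^{\tau+1}\big)^{q+1}\langle j-k\rangle^{-1}. \tag{6.2}$$
The same bound holds for divisors of the second kind, with $k=0$.

**Proposition 6.1.** *There exists $\sigma$ such that the following holds for small $\varepsilon$. Let $\gamma\in(0,1)$ satisfy $\gamma^{-\sigma}\le\varepsilon^{-1/2}$, and let $N\ge1$. Suppose that $Z$ satisfies (5.4) and is $(\gamma,N)$-non-resonant on $O$. Then there exists $\hat Z$, defined on $O$, such that for all $s$*
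$$\|\hat Z\|_0\le C\gamma^{-\sigma}\|\mathcal F(Z)\|_\sigma,\qquad \|\hat Z\|_s\le C_s\gamma^{-\sigma}(1+\|Z\|_{s+\sigma}), \tag{6.3}$$
$$\|\mathcal F(Z)+d\mathcal F(Z)\hat Z\|_0\le C_s\gamma^{-\sigma}\Big(\|\mathcal F(Z)\|_\sigma^2+N^{-s}(1+\|Z\|_{s+\sigma})\Big). \tag{6.4}$$

*Proof.* Let $\mathsf c=(\hat\omega,\lambda,\alpha_0)\in\mathbb C^{2d+1}$ be constants, depending on $b$, to be chosen below. We solve (3.1) with
$$f=-F(z)-\partial_\omega F(z)\hat\omega-\Big(\sum_{j\in\mathbb S}\lambda_j\sin\varphi_j\,e_j,\ 0,\ 0\Big). \tag{6.5}$$

**Step 1: the wave equation.** The matrix $U$ is inverted in $1+\mathfrak B^+$ by a Neumann series. Let $\mathsf g=U^{-1}\mathsf f$, and let $\ell\in\mathbb C^{2d}$ be the average in $\varphi$ of its components with $|j|\in\mathbb S$. By (6.2), we can solve
$$(\partial_t-i\mathcal N)\tilde y=\Pi_N\mathsf g-\ell$$
with $\tilde y$ valued in $\mathfrak s_2$, taking its block $(l,j)=(0,0)$ to be zero. Then
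$$\mathcal LU\tilde y=\mathsf f+\mathsf r_0,\qquad \mathsf r_0=G\tilde y-U\Pi_N^\perp\mathsf g-U\ell.$$

The error $\mathsf r_0$ need not be smooth in $x$, so we correct it. The multiplier $T=(\partial_t-i\mathcal D)^{-1}(1-\Pi^{\rm c})$ maps $\mathfrak s_1$ to $\mathfrak s_2$ with no loss in $l$, and so do its $b$-derivatives. Since $\|\mathcal R\|_0\le C\sqrt\varepsilon$, we may set
$$y=U\tilde y-T(1-\mathcal RT)^{-1}\mathsf r_0.$$
From $\mathcal LT=1-\mathcal RT-\Pi^{\rm c}$ we get
$$\mathcal Ly=\mathsf f+\mathsf r,\qquad \mathsf r=\Pi^{\rm c}(1-\mathcal RT)^{-1}\mathsf r_0.$$
Lemma 5.2 now gives a smooth solution of (3.1). It depends linearly on $(F,\mathsf c)$, and
$$(\mathsf g,\tilde y,y,h,\alpha)\prec\gamma^{-\sigma}(F,\mathsf c),\qquad (\rho_1,\rho_2)\prec\mathsf r_0. \tag{6.6}$$

**Step 2: choice of the constants.** We impose the $2d+1$ linear conditions
$$\ell=0,\qquad \int_{\mathbb T^d\times I}\frac{\xi_x}{\xi_+\xi_-}\,\alpha=0. \tag{6.7}$$
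Consider first their matrix with respect to $\mathsf c$ when $\varepsilon=0$ and $Z=Z_0$. In that case
$$\partial_{\omega_j}F=(2\Omega_j\mathtt a_j\cos\varphi_j\,e_j,\,0,\,0)\qquad\text{and}\qquad\alpha=\alpha_0.$$
The last condition thus determines $\alpha_0$. For $\alpha_0=0$, formula (5.2) gives
$$\ell_{\pm j}=\pm\frac{2\Omega_j\mathtt a_j\hat\omega_j\mp i\lambda_j}{4i\Omega_j},\qquad j\in\mathbb S.$$
The matrix is therefore invertible, uniformly on $J$.

In general, $\ell$ involves no small divisor, so its rows change by $O(\sqrt\varepsilon)$ in $C^q$. By (5.3), the contribution of $y$ to the last row is $O(\varepsilon\gamma^{-\sigma})$. The rest of that row changes by $O(\sqrt\varepsilon)$. Hence (6.7) has a unique solution, and $\|\mathsf c\|_0\le C\gamma^{-\sigma}\|F\|_\sigma$.

**Step 3: the vector field.** Let $\beta_\pm=\Pi_N(\alpha/2\xi_\mp)$, and set
$$Y^\pm_l(x)=\pm\theta_l\,e^{\pm i(\omega\cdot l)x}+\int_0^xe^{\pm i(\omega\cdot l)(x-x')}(\beta_\mp)_l(x')\,dx'.$$
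Then $\partial_\mp Y^\pm=\beta_\mp$, and $Y^++Y^-=0$ at $x=0$. The condition at $x=\frac\pi2$ prescribes $2i\theta_l\sin(\frac\pi2\omega\cdot l)$.

For $0<|l|\le N$, this sine has modulus at least $\gamma\langle l\rangle^{-\tau}$. For $l=0$, the condition holds by (6.7). We take $\theta_l=0$ if $l=0$ or $|l|>N$. Thus (3.2) holds with
$$Y\prec\gamma^{-\sigma}\alpha,\qquad \rho_\pm=-\Pi_N^\perp(\alpha/2\xi_\mp).$$

Since $\ell=0$, each residual is controlled by $G\tilde y$, $\Pi_N^\perp\mathsf g$ or $\Pi_N^\perp(\alpha/2\xi_\mp)$. By (6.6) and (5.5), the error in Lemma 3.1 is bounded by the right-hand side of (6.4).

Let $\hat z$ be the real part of $(h+Y\psi,Y\xi,\hat\omega)$, with its first two components replaced by their even parts in $\varphi$. This projection commutes with $dF(z)$. It fixes $F(z)$ and removes the last term of (6.5), which is odd. Consequently $\hat z\prec\gamma^{-\sigma}F$, and $F+dF(z)\hat z$ satisfies (6.4).

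**Step 4: the reducibility equation.** Let $\mathcal E=U^{-1}(G+d_zG\,\hat z)$, and look for $\hat U=U\Psi$. We have
$$G+dG[\hat z,\hat U,\hat{\mathcal N}]=U\big(\mathcal E+\partial_t\Psi-i[\mathcal N,\Psi]+i\hat{\mathcal N}\big)+G\Psi.$$
Choose $\hat{\mathcal N}$ so that $i\hat{\mathcal N}$ cancels the block diagonal part of the average of $\mathcal E$. Choose $\Psi$ to cancel the other blocks of $\Pi_N\mathcal E$. By (6.2), $\Psi$ takes values in $\mathfrak B^+$ and $\Psi\prec\gamma^{-\sigma}\mathcal E$. The remaining error is $U\Pi_N^\perp\mathcal E+G\Psi$, which satisfies (6.4).

Finally, $\hat Z=(\hat z,\hat U,\hat{\mathcal N})\prec\gamma^{-\sigma}\mathcal F(Z)$. This gives (6.3) after a last increase of $\sigma$. ∎

## 7 Nash–Moser iteration and measure estimates

We first construct a zero of $\mathcal F$ on a set of parameters. We then estimate the measure of that set and return to the spacetime.

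### 7.1 The iteration

With $\sigma$ now fixed, set
$$\mathtt p=q(\tau+3)+2\sigma,\qquad \mu=2\mathtt p+2,\qquad \gamma=\varepsilon^{3/(16\mu)},\qquad N_n=\gamma^{-(3/2)^n}.$$
In particular $\gamma^{-\sigma}\le\varepsilon^{-1/2}$.

**Proposition 7.1.** *For small $\varepsilon$ there exists $Z_\infty$, defined on $J$, such that $\|Z_\infty-Z_0\|_s\le C_s\varepsilon^{9/16}$ for all $s$, and such that $\mathcal F(Z_\infty)=0$ on the closed set*
$$\mathcal C_\varepsilon=\{b\in J:\ Z_\infty\text{ is }(3\gamma,\infty)\text{-non-resonant at }b\}.$$

*Proof.* Put $\mathcal G_0=O_0=J$. Given $Z_n$ on $J$, let $\mathcal G_{n+1}$ be the set of $b\in\mathcal G_n$ at which $Z_n$ is $(2\gamma,N_n)$-non-resonant. Let $O_{n+1}$ and $O'_{n+1}$ be its neighbourhoods in $J$ of radii $N_n^{-\tau-3}$ and $2N_n^{-\tau-3}$. Then $O'_{n+1}\subset O_n$.

Under (5.4), the divisors with $|l|\le N_n$ are $CN_n$-Lipschitz in $b$. So $Z_n$ is $(\gamma,N_n)$-non-resonant on $O'_{n+1}$, and Proposition 6.1 provides $\hat Z_n$ on that set. Choose a cut-off $\chi_n(b)$ supported in $O'_{n+1}$ and equal to $1$ on $O_{n+1}$, with $\|\chi_n\|_0\le CN_n^{q(\tau+3)}$. Define
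$$Z_{n+1}=Z_n+\chi_nS_{N_n}\hat Z_n.$$

We prove by induction that $Z_n$ satisfies (5.4) on $J$ and that
$$\|\mathcal F(Z_n)\|_0\le N_n^{-4\mu}\qquad\text{on }O_n. \tag{7.1}$$
This holds for $n=0$, because $N_0^{-4\mu}=\varepsilon^{3/4}$. Assume that it holds up to rank $n$.

*High norms.* By (4.2) and (6.3), for $s\ge\sigma$ and $k\le n$,
$$1+\|Z_{k+1}\|_s\le C_sN_k^{\mathtt p}(1+\|Z_k\|_s).$$
Thus $N_k^{-\mu}(1+\|Z_k\|_s)$ is multiplied by at most $C_s/N_k$ at each step. It follows that $\|Z_n\|_s\le C'_sN_n^\mu$ for every $s$, with $C'_s$ independent of $n$ and $\varepsilon$.

*Size of the increment.* By (5.5) and (6.3), all the norms of $\mathcal F(Z_n)$ and of $\hat Z_n$ are $O(N_n^{\mu+\sigma})$. Interpolating between (7.1) and a sufficiently high norm, we obtain successively, for every $s$,
$$\|\mathcal F(Z_n)\|_s\le C_sN_n^{1-4\mu},\qquad \|\hat Z_n\|_s\le C_sN_n^{\sigma+2-4\mu},\qquad \|Z_{n+1}-Z_n\|_s\le C_sN_n^{-3\mu}. \tag{7.2}$$
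These bounds hold on $O_n$, $O'_{n+1}$ and $J$ respectively. Since $N_0^{-3\mu}=\varepsilon^{9/16}$, the state $Z_{n+1}$ satisfies (5.4).

*The new error.* On $O_{n+1}$, Taylor's formula and (5.5) give
$$\|\mathcal F(Z_{n+1})\|_0\le\|\mathcal F(Z_n)+d\mathcal F(Z_n)\hat Z_n\|_0+C\|(1-S_{N_n})\hat Z_n\|_\sigma+C\|\hat Z_n\|_\sigma^2.$$
We apply (6.4) and (4.2) with a large fixed index, together with (7.2). The right-hand side is then at most $CN_n^{2\sigma+4-8\mu}$, which is less than $N_n^{-6\mu}=N_{n+1}^{-4\mu}$. Only finitely many indices $s$ were needed to close the induction, so a single smallness condition on $\varepsilon$ suffices.

By (7.2), the sequence $Z_n$ converges in every norm to a limit $Z_\infty$. For $|l|\le N_n$, the divisors of $Z_n$ and $Z_\infty$ differ by at most $CN_n^{1-3\mu}\le\gamma N_n^{-\tau}$. Hence $\mathcal C_\varepsilon\subset\mathcal G_n$ for all $n$, and (7.1) gives $\mathcal F(Z_\infty)=0$ on $\mathcal C_\varepsilon$. ∎

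### 7.2 Measure of the final set

We use the following form of Rüssmann's lemma [20, Theorem 17.1]. Let $u$ be a real function with $\|u\|_{C^q(J)}\le C_1$ and $\min_J\max_{i\le q-1}|u^{(i)}|\ge\varrho_1>0$. Then
$$|\{b\in J:|u(b)|\le\theta\}|\le C\theta^\upsilon\qquad\text{for all }\theta>0,$$
where $C$ depends only on $J,q,C_1,\varrho_1$.

**Proposition 7.2.** *For small $\varepsilon$, we have $|J\setminus\mathcal C_\varepsilon|\le C\gamma^{\upsilon^2/2}$.*

*Proof.* For $Z_\infty$, the quantities $\omega-\omega_{\rm Eq}$, $\mathcal N_0$ and $|j|(\mathcal N_j-\Omega_j)$ are $O(\sqrt\varepsilon)$ in $C^q(J)$. By (3.4), the divisors of order $0$ are bounded below by a positive constant.

Fix $l\ne0$. Only the divisors with $|n|\le C|l|$ or $|j-k|\le C|l|$ can be small, where $k=0$ for divisors of the second kind. After division by $|l|$, such a divisor has the form $u\,\mathrm{Id}+O(\sqrt\varepsilon)$ in $C^q(J)$, on a space of dimension $D\le4d^2$. Here $u$ is bounded in $C^q(J)$, and $\max_{i\le q_0}|u^{(i)}|\ge\varrho$ by Lemma 3.3.

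The power $u^D$ vanishes to order at most $Dq_0\le q-1$ at each point. By compactness of the set of possible jets of $u$, the quantity $\max_{i\le q-1}|(u^D)^{(i)}|$ is bounded below uniformly. Rüssmann's lemma thus applies to the real part of the determinant, which is $u^D+O(\sqrt\varepsilon)$. A singular value smaller than $\theta$ forces this determinant to be $O(\theta)$. Each divisor therefore satisfies
$$\big|\{b\in J:\ \text{its smallest singular value is}\le\theta\}\big|\le C\theta^\upsilon. \tag{7.3}$$

Take $\theta=3\gamma|l|^{-\tau}$. Consider the divisors of the first two kinds, together with those of the third kind for which $\min(|j|,|k|)\le\theta^{-\upsilon/2}$. There are at most $C|l|\theta^{-\upsilon/2}$ of them. By (7.3) they exclude a set of measure at most $C|l|\theta^{\upsilon/2}$.

For the remaining divisors, $\mathcal N_j-\mathcal N_k$ is within $C\theta^{\upsilon/2}$ of an integer. If one of them is smaller than $\theta$, then $|\omega\cdot l+n|\le C\theta^{\upsilon/2}$ for some $|n|\le C|l|$. By (7.3), this excludes a set of measure at most $C|l|\theta^{\upsilon^2/2}$.

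Summing over $l$ and using (3.5), we conclude that
$$|J\setminus\mathcal C_\varepsilon|\le C\gamma^{\upsilon^2/2}\sum_{l\ne0}|l|^{-d-1}\le C\gamma^{\upsilon^2/2}.\qquad∎$$

### 7.3 Proof of Theorem 1.1

The measure estimate follows from Proposition 7.2, with $\delta=3\upsilon^2/(32\mu)$. Let $b\in\mathcal C_\varepsilon$. The vector $\omega$ is Diophantine and $F(z_\infty)=0$. By Lemmas 2.1 and 2.2, the pair (2.1), evaluated at $\varphi=\omega t$, solves (1.1) for $0<x<\frac\pi2$.

**Smoothness at the centre.** Suppose that $\psi$ and $\xi$ are known modulo $x^k$, with $k\ge2$. By (2.6), $M$ is then known modulo $x^{k+1}$, and $H$ and $P$ are known modulo $x^{k-1}$. The equations $F_1=F_2=0$ then determine $\psi$ and $\xi$ modulo $x^{k+1}$. So the Taylor series at $x=0$ are determined by $\psi_x|_{x=0}$ and $\xi_x|_{x=0}$.

The equations and these data are invariant under $(\psi,\xi,M)(x)\mapsto-(\psi,\xi,M)(-x)$. Hence the three series are odd. It follows that $r$ has an odd series, while $\phi$ and the coefficient of $-dt^2+dx^2$ have even series. This coefficient equals $r_x^2$ at $x=0$. Therefore $g$ and $\phi$ are smooth in Cartesian coordinates.

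**Return to the gauge (1.2).** Let $\Lambda$ be the average of $\xi_x(\cdot,\frac\pi2)$. Define $\vartheta$ on $\mathbb T^d\times I$ by
$$\xi_x\vartheta_x=\xi_t(1+\vartheta_t),\qquad 1+\vartheta_t=\xi_x/\Lambda\quad\text{at }x=\tfrac\pi2,$$
with zero average at $x=\frac\pi2$. The boundary equation is solvable because $\omega$ is Diophantine, and the interior one is a transport equation in $x$. In every $C^s$ norm we have $\vartheta=O(\gamma^{-1}\varepsilon^{9/16})$, which tends to zero.

The functions $t'=\Lambda(t+\vartheta(\omega t,x))$ and $x'=\xi(\omega t,x)$ are orthogonal coordinates. In these coordinates $g$ takes the form (1.2), with the same $A$ and with
$$B=\frac{\xi_x^2}{A\,(\partial_tt')^2}.$$
At infinity $A=B=1$, and $F_3=0$ becomes (1.3).

The map $(\varphi,x)\mapsto(\varphi+\omega\vartheta,\xi)$ is a diffeomorphism of $\mathbb T^d\times I$ which tends to the identity as $\varepsilon\to0$. Hence the solution is quasi-periodic in $t'$, with Diophantine frequency vector $\omega/\Lambda$. The limits stated in the theorem follow from Proposition 7.1.

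**The curvature.** The trace of (1.1) gives $\mathrm{Scal}(g)=-12+2|d\phi|_g^2-8\phi^2$. At the centre, the coefficient of $\cos2\varphi_j$ in this function is
$$\varepsilon\,(\Omega_j^2-4)\,\mathtt a_j^2\,e_j'(0)^2+o(\varepsilon).$$
By (1.4), $\Omega_j\ne2$, so this coefficient does not vanish for small $\varepsilon$. The proof of Theorem 1.1 is complete. ∎

## References

[1] S. Alinhac, *Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels*, Comm. Partial Differential Equations 14 (1989).

[2] D. Bambusi, M. Berti, E. Magistrelli, *Degenerate KAM theory for partial differential equations*, J. Differential Equations 250 (2011).

[3] M. Berti, B. Langella, D. Silimbani, *Time periodic solutions of completely resonant Klein–Gordon equations on $\mathbb S^3$*, arXiv:2308.05678.

[4] P. Bizoń, D. Hunik-Kostyra, M. Maliborski, *AdS Robin solitons and their stability*, Class. Quantum Grav. 37 (2020).

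[5] P. Bizoń, A. Rostworowski, *Weakly turbulent instability of anti-de Sitter spacetime*, Phys. Rev. Lett. 107 (2011).

[6] A. Chatzikaleas, J. Smulevici, *Non-linear periodic waves on the Einstein cylinder*, arXiv:2201.05447.

[7] A. Chatzikaleas, J. Smulevici, *Time periodic solutions and Nekhoroshev stability to non-linear massive Klein–Gordon equations in Anti-de Sitter*, arXiv:2304.12784.

[8] A. Chatzikaleas, J. Smulevici, *On the Fourier analysis of the Einstein–Klein–Gordon system: limiting behaviour of the Fourier coefficients*, arXiv:2611.30759.

[9] M. Choptuik, J. E. Santos, B. Way, *Charting islands of stability with multioscillators in anti-de Sitter space*, Phys. Rev. Lett. 121 (2018).

[10] Ó. J. C. Dias, G. T. Horowitz, D. Marolf, J. E. Santos, *On the nonlinear stability of asymptotically anti-de Sitter solutions*, Class. Quantum Grav. 29 (2012).

[11] B. Grébert, L. Thomann, *KAM for the quantum harmonic oscillator*, Comm. Math. Phys. 307 (2011).

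[12] S. R. Green, A. Maillard, L. Lehner, S. L. Liebling, *Islands of stability and recurrence times in AdS*, arXiv:1507.08261.

[13] R. S. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982).

[14] Z. Hassainia, E. Roulley, *Boundary effects on the emergence of quasi-periodic solutions for Euler equations*, Nonlinearity 38 (2025).

[15] G. Holzegel, C. Warnick, *The Einstein–Klein–Gordon–AdS system for general boundary conditions*, J. Hyperbolic Differ. Equ. 12 (2015).

[16] M. Maliborski, A. Rostworowski, *Time-periodic solutions in an Einstein AdS–massless-scalar-field system*, Phys. Rev. Lett. 111 (2013).

[17] R. Masachs, B. Way, *New islands of stability with double-trace deformations*, Phys. Rev. D 100 (2019).

[18] G. Moschidis, *A proof of the instability of AdS for the Einstein–massless Vlasov system*, Invent. Math. 231 (2023).

[19] J. Moser, *Convergent series expansions for quasi-periodic motions*, Math. Ann. 169 (1967).

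[20] H. Rüssmann, *Invariant tori in non-degenerate nearly integrable Hamiltonian systems*, Regul. Chaotic Dyn. 6 (2001).

[21] E. Zehnder, *Generalized implicit function theorems with applications to some small divisor problems, I*, Comm. Pure Appl. Math. 28 (1975).
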